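\documentclass[12pt,twoside]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newtheorem{theo}{Theorem}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{defn}{Definition}

\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\BM}{\mathbb{B}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Dilated series with small gaps]
{Dilated series below the Hadamard gap condition and a conjecture of Erd\H os}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the conjecture of Erd\H os that trigonometric sums with frequencies $\lfloor e^{k^\alpha}\rfloor$ obey the central limit theorem for every $\alpha>0$. The same holds for $\lfloor h(k)\rfloor$, where $h$ is any smooth function from a Hardy field that grows faster than all polynomials. The proof combines dyadic martingales with a count of lattice points near transcendental curves and surfaces. For dilated series along $\lfloor e^{k^\alpha}\rfloor$, $0<\alpha<1$, including Davenport series, we obtain an almost sure invariance principle and a criterion for almost everywhere convergence or divergence. We also obtain the law of the iterated logarithm for the discrepancy.
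\end{abstract}

\maketitle

\section{Introduction}

This paper concerns two problems on dilated functions $f(n_kx)$, where $f$ is $1$-periodic with mean zero and $(n_k)_{k\ge1}$ is an increasing sequence of positive integers. Both ask how far these functions behave like independent random variables on $[0,1]$, equipped with the Lebesgue measure $\P$.

The first is the almost everywhere (a.e.) convergence of the {\em dilated series}
\begin{equation}\label{DS}
\sum_{k=1}^\infty a_kf(n_kx).
\end{equation}
Independence would suggest convergence a.e. when $\sum a_k^2<\infty$, and divergence a.e. otherwise. Cuny and Fan \cite{CF} proved the first implication by martingale methods, under a sharp regularity condition on $f$ and the Hadamard gap condition $n_{k+1}/n_k\ge q>1$. For the Davenport functions
$$
f_\lambda(x)=\sum_{m=1}^\infty\frac{\sin2\pi mx}{m^\lambda}\qquad(\lambda>1/2)
$$
they showed that $\sum a_k^2<\infty$ is also necessary, and they raised the question of a.e. divergence. Without a gap condition, $\sum a_k^2<\infty$ is no longer sufficient, even for $f_1$ (see \cite{ABS,LR}).

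The second problem is the distribution of the partial sums. Salem and Zygmund \cite{SZ} proved that, under the Hadamard condition,
\begin{equation}\label{CLT}
\lim_{N\to\infty}\P\Big(\sum_{k\le N}\cos2\pi n_kx\le t\sqrt{N/2}\Big)
=\frac1{\sqrt{2\pi}}\int_{-\infty}^te^{-u^2/2}du\qquad(t\in\R).
\end{equation}
In 1962, Erd\H os \cite{Erdos} weakened the condition to $n_{k+1}/n_k\ge1+c_k/\sqrt k$ with $c_k\to\infty$, which is the best possible gap condition. His theorem covers $n_k=\lfloor e^{k^\alpha}\rfloor$ for $\alpha>1/2$, and he conjectured that \eqref{CLT} holds for this sequence for every $\alpha>0$. Murai \cite{Murai} proved this for $\alpha>4/9$, and Kaufman \cite{Kaufman} treated the frequencies $e^{ck^\alpha}$ for almost every $c$. To our knowledge the conjecture has remained open for $\alpha\le4/9$. Other slowly growing sequences satisfying \eqref{CLT} come from random constructions \cite{Berkes79} and from finitely generated semigroups \cite{FP,Philipp94}. We refer to \cite{ABT} for a survey.

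\medskip

We shall work with a class of sequences that is much larger than the one in the conjecture.

\begin{defn}\label{regular}
Let $h$ be smooth on a half-line $[x_0,\infty)$, with $h>0$ and $h'>0$, and put $W=h/h'$. We call $h$ {\em regular} if
$$
\lim_{x\to\infty}\frac{W(x)^jh^{(j)}(x)}{h(x)}=1\qquad\text{for every }j\ge2.
$$
A strictly increasing sequence $(n_k)$ of positive integers is {\em regular} if there is a regular function $h$ such that $n_k=h(k)(1+O(k^{-A}))$ for every $A>0$.
\end{defn}

If $h$ is regular, then $\lfloor h(k)\rfloor$ is a regular sequence after a change of finitely many terms, which affects none of our conclusions. Every smooth function from a Hardy field that grows faster than all polynomials is regular (Lemma \ref{local}). Examples are
$$
e^{x^\alpha}\ (\alpha>0),\qquad e^{(\log x)^\beta}\ (\beta>1),\qquad x^{\log\log x}.
$$
The partition numbers $p(k)$ also form a regular sequence, since the first term of the Hardy--Ramanujan expansion has relative error $O(e^{-c\sqrt k})$.

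\medskip

\noindent{\bf Theorem A.} {\it Every regular sequence satisfies the central limit theorem \eqref{CLT}. In particular, the conjecture of Erd\H os is true.}

\medskip

Thus, for sequences defined by such formulas, any growth beyond polynomial is enough. The arithmetic reason is the following estimate.

\medskip

\noindent{\bf Theorem B.} {\it Let $(n_k)$ be regular and $\eps>0$. The equation $n_a+n_b=n_c+n_d$ has $O(N^{7/4+\eps})$ solutions with $a,b,c,d\le N$ and $\{a,b\}\ne\{c,d\}$.}

\medskip

For a general function $f$ we make two more assumptions. The first is that, for some $0<\alpha<1$ and $c>0$,
\begin{equation}\label{H1}\tag{H1}
W(x)=O(x^{1-\alpha})\quad\text{and}\quad W'(x)\ge c/x\quad\text{for large }x.
\end{equation}
This holds for $\lfloor e^{k^\alpha}\rfloor$ with $0<\alpha<1$, and for $p(k)$. It excludes $2^k$, for which the sums may telescope. The second is that $f\in L^2(\R/\Z)$ is real and, for some $0<\gamma\le1$,
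\begin{equation}\label{H2}\tag{H2}
\widehat f(0)=0\quad\text{and}\quad\sum_{|u|\ge M}|\widehat f(u)|^2=O(M^{-2\gamma}).
\end{equation}
This covers the centered functions that are H\"older continuous or of bounded variation, and the Davenport functions $f_\lambda$ with $\lambda>1/2$.

\medskip

\noindent{\bf Theorem C.} {\it Let $(n_k)$ be regular and assume \eqref{H1} and \eqref{H2}. There is $\delta=\delta(\alpha,\gamma)\in(0,1/2)$ with the following property. For every sequence $(c_k)\subset[-1,1]$ there is a standard Brownian motion $\BM$, defined on the enlarged probability space $[0,1]^2$, such that almost surely
$$
\sum_{k\le N}c_kf(n_kx)=\BM\Big(\|f\|_2^2\sum_{k\le N}c_k^2\Big)+O(N^{1/2-\delta}).
$$}

\noindent In particular, $\sum_{k\le N}f(n_kx)$ satisfies the central limit theorem and the law of the iterated logarithm with the variance $\|f\|_2^2$ of the independent case. For the series \eqref{DS} we deduce the following alternative.

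\medskip

\noindent{\bf Theorem D.} {\it Let $(n_k)$, $f\ne0$ and $\delta$ be as in Theorem C. Let $(a_k)$ be real, and suppose either that $|a_k|$ is non-increasing or that $a_k=O(k^{-(1-\delta)/2})$. Then \eqref{DS} converges a.e. if $\sum a_k^2<\infty$, and diverges a.e. if $\sum a_k^2=\infty$.}

\medskip

For such coefficients, this carries the criterion of \cite{CF} for Davenport series over to $\lfloor e^{k^\alpha}\rfloor$, $0<\alpha<1$, with a.e. divergence in the second case. We do not know whether the restriction on $(a_k)$ can be removed.

Our last application is to the discrepancy
$$
D_N(x)=\sup_{0\le s<t\le1}\Big|\frac1N\#\{k\le N:\{n_kx\}\in[s,t)\}-(t-s)\Big|.
$$

\noindent{\bf Theorem E.} {\it If $(n_k)$ is regular and satisfies \eqref{H1}, then
$$
\limsup_{N\to\infty}\frac{ND_N(x)}{\sqrt{2N\log\log N}}=\frac12\qquad\text{a.e.}
$$}

\noindent Philipp \cite{Philipp75} proved that this limsup is finite under the Hadamard condition, and Berkes and Philipp \cite{BerkesPhilipp} showed that no weaker gap condition suffices for that.

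\medskip

The probabilistic side of the proofs follows known lines. The approximation of blocks by martingale differences goes back to Berkes \cite{Berkes76} and to Philipp and Stout \cite{PS}, and we use the dyadic filtration as in \cite{CF}. The reduction of limit theorems to Diophantine equations is also classical (see \cite{ABT}). Our contribution is the count of the solutions. We regard them as lattice points lying extremely close to transcendental curves and surfaces, and adapt the method of Bombieri and Pila \cite{BP,Pila}.

\medskip

Section \ref{SectMart} contains the martingale tools, and Section \ref{SectPoints} a general counting theorem. In Section \ref{SectEq} we apply them to regular sequences and prove Theorems A and B. Section \ref{SectDS} treats dilated series (Theorems C and D), and Section \ref{SectDisc} the discrepancy (Theorem E). We write $e(x)=e^{2\pi ix}$, and $U\ll V$ means $U=O(V)$. Implied constants may depend on the sequence $(n_k)$ and on the fixed exponents.

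\section{Analysis using the dyadic filtration}\label{SectMart}

Let $\E^w$ be the conditional expectation with respect to the partition of $[0,1)$ into dyadic intervals of length $2^{-w}$.

\subsection{Two auxiliary inequalities}

\begin{lem}\label{approx}
Let $R\ge1$ and let $X$ be a real trigonometric polynomial whose frequencies $n$ satisfy $2^{w+R}\le|n|\le2^{w'-R}$. Put $Y=\E^{w'}X-\E^wX$. Then
$$
\|X-Y\|_2\ll2^{-R/2}\|X\|_2,\qquad\|X-Y\|_\infty\ll2^{-R}\sum_n|\widehat X(n)|.
$$
\end{lem}

\begin{proof}
The oscillation of $e(nx)$ on an interval of length $2^{-w'}$ is at most $2\pi|n|2^{-w'}$. Its mean on an interval of length $2^{-w}$ has modulus at most $2^w/|n|$. This gives the second bound.

By the Poincar\'e inequality, $\|X-\E^{w'}X\|_2\le2^{-w'}\|X'\|_2\ll2^{-R}\|X\|_2$. For the step function $g=\E^wX$, the sequence $n\widehat g(n)$ has period $2^w$. Hence $|\widehat g(n+j2^w)|\le|\widehat g(n)|/(j+1)$ for $1\le n\le2^w$ and $j\ge0$. It follows that
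$$
\|g\|_2^2=\int Xg\le\|X\|_2\Big(\sum_{|n|\ge2^{w+R}}|\widehat g(n)|^2\Big)^{1/2}\ll2^{-R/2}\|X\|_2\|g\|_2,
$$
which gives the first bound.
\end{proof}

The next lemma is the usual Rademacher--Menshov argument.

\begin{lem}\label{RM}
Let $\xi_1,\dots,\xi_N\in L^p$, $p\ge1$. Suppose that $\sum_E\|\sum_{k\in E}\xi_k\|_p^p\le\Lambda$ for every family of disjoint intervals $E\subset\{1,\dots,N\}$. Then
$$
\Big\|\max_{n\le N}\Big|\sum_{k\le n}\xi_k\Big|\Big\|_p\ll\Lambda^{1/p}\log2N.
$$
\end{lem}

\begin{proof}
Each set $\{1,\dots,n\}$ is a union of disjoint dyadic intervals of distinct lengths. For each length, the maximum of $|\sum_{k\in E}\xi_k|$ over the dyadic intervals $E$ of that length has norm at most $\Lambda^{1/p}$.
\end{proof}

\subsection{A criterion for the central limit theorem}

For a strictly increasing sequence of positive integers, put
\begin{gather*}
Q_N=\#\{a,b,c,d\le N:\ n_a+n_b=n_c+n_d,\ \{a,b\}\ne\{c,d\}\},\\
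L_N=\max_{X>0}\#\{k\le N:\ X\le n_k<2X\}.
\end{gather*}

\begin{prop}\label{criterion}
If $Q_N=o(N^2)$ and $L_N=o(N)$, then \eqref{CLT} holds.
\end{prop}

\begin{proof}
We use McLeish's theorem \cite[Theorem 2.3]{McLeish}. It states that the row sums of a martingale difference array $(Y_i)$ are asymptotically standard normal if $\max_i|Y_i|$ is bounded in $L^2$, and if $\max_i|Y_i|\to0$ and $\sum_iY_i^2\to1$ in probability.

Let $R=\lfloor(N/L_N)^{1/3}\rfloor$, so that $R\to\infty$, and let $N_i=\lfloor iN/R\rfloor$. For $1\le i\le R$ put
\begin{gather*}
\Delta_i=\{k:N_{i-1}+(2R+1)L_N<k\le N_i\},\\
U_i=N^{-1/2}\sum_{k\in\Delta_i}e(n_kx),\qquad X_i=\sqrt2\,{\rm Re}\,U_i.
\end{gather*}
Only $o(N)$ indices have been omitted. By orthogonality, it suffices to treat $\sum_iX_i$.

Let $w_0=0$ and define the integer $w_i$ by $2^Rn_{N_i}\le2^{w_i}<2^{R+1}n_{N_i}$. We have $n_{k+L_N}\ge2n_k$ whenever $k+L_N\le N$. Therefore $2^{w_{i-1}+R}\le n_k\le2^{w_i-R}$ for $k\in\Delta_i$. By Lemma \ref{approx}, the martingale differences $Y_i=\E^{w_i}X_i-\E^{w_{i-1}}X_i$ satisfy
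$$
\sum_i\|X_i-Y_i\|_2\ll R2^{-R/2}\to0.
$$
So it is enough to check McLeish's three conditions for the $X_i$.

Since $\sum_i|\Delta_i|^2\ll N^2/R$, we have
$$
\sum_i\|U_i\|_4^4\le N^{-2}\Big(2\sum_i|\Delta_i|^2+Q_N\Big)\to0.
$$
Thus $\max_i|X_i|\to0$ in $L^4$. Next, $X_i^2=|U_i|^2+{\rm Re}\,U_i^2$. The $U_i^2$ have disjoint spectra, so $\sum_iU_i^2\to0$ in $L^2$ by the same estimate. Finally, $\sum_i|U_i|^2$ has mean $1-o(1)$ and variance at most $N^{-2}(\sum_i|\Delta_i|^2+Q_N)=o(1)$.
\end{proof}

\section{Rational points near a transcendental graph}\label{SectPoints}

\begin{defn}
Let $r\in\{1,2\}$. A {\em model family} is a family $(\psi_\xi)$ of real analytic functions on a fixed closed ball around $0\in\R^r$, indexed by a compact set, with two properties. Every derivative $\partial^\nu\psi_\xi(s)$ is continuous in $(\xi,s)$. No $\psi_\xi$ is algebraic, that is, $P(s,\psi_\xi(s))\not\equiv0$ for every polynomial $P\ne0$.
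\end{defn}

\begin{theo}\label{points}
Fix a model family, $0<\eps<1$ and an integer $B\ge1$. There are constants $A,J,C,\eta>0$ such that the following holds for all integers $N\ge C$.

Let $\phi$ be smooth on $K=[-N^{-\eps},N^{-\eps}]^r$, and suppose that for some $\xi$ we have $|\partial^\nu(\phi-\psi_\xi)|\le\eta$ on $K$ for all $|\nu|\le J$. Let $T$ be an affine bijection of $\R^{r+1}$ such that all coefficients of $T$ and $T^{-1}$ have modulus at most $N^B$. Say that $z\in\R^{r+1}$ is {\em good}, with {\em parameter} $s\in K$, if
$$
|z-T(s,\phi(s))|\le N^{-A}\quad\text{and}\quad qz\in\Z^{r+1}\text{ for some integer }1\le q\le N^B.
$$
\indent{\rm(i)} If $N^{-4B}\le\rho\le1$, the parameters of the good points can be covered by $C\rho^{1-r}$ cubes of side $\rho$.\\
\indent{\rm(ii)} If $r=1$, there are at most $C$ good points.
\end{theo}

\noindent{\bf Remark.} This is a variant of the results of Bombieri and Pila \cite{BP} on curves and of Pila \cite{Pila} on surfaces. We construct the auxiliary polynomial by the pigeonhole principle, as Wilkie does in \cite{Wilkie}. Rational points near definable sets were counted by Habegger \cite{Habegger}. Here we need uniformity over graphs that are merely smooth, so we give a full proof.

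\begin{proof}
We take $\eta\le1$ and $N$ large. Implied constants do not depend on $N,\phi,\xi,T$ or $\rho$.

\smallskip

{\it Step 1: the good points lie on a hypersurface of bounded degree.}
For an integer $D\ge1$ put
$$
E=2(B+1)D,\qquad J_1=\lceil E/\eps\rceil,\qquad\mu=\binom{D+r+1}{r+1}.
$$
As $D\to\infty$ we have $EJ_1^r\ll D^{r+1}$ and $D\mu\gg D^{r+2}$. Fix $D$ such that $D\mu>EJ_1^r$. We shall take $J\ge J_1$ and $A\ge E$.

Write $\Gamma(s)=T(s,\phi(s))$. There are more than $N^{D\mu}$ polynomials $P$ in $r+1$ variables, of degree at most $D$, with coefficients in $\{0,\dots,N^D\}$. For each of them, the derivatives of $P\circ\Gamma$ of order at most $J_1$ are $O(N^{E/2})$ on $K$. Record the derivatives of order less than $J_1$ at $0$, each with precision $N^{-E/2}$. There are $O(N^{EJ_1^r})$ possible records, so two polynomials have the same record. Let $P\ne0$ be their difference. By Taylor's formula,
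$$
|P\circ\Gamma|\ll N^{-E/2}+N^{E/2-\eps J_1}\ll N^{-E/2}\quad\text{on }K.
$$
The gradient of $P$ is $O(N^{E/2})$ within distance $1$ of $\Gamma(K)$. So a good point $z$ satisfies $|P(z)|\ll N^{-E/2}$. The integer $q^DP(z)$ is then $O(N^{-D})$, and hence $P(z)=0$.

\smallskip

{\it Step 2: the order of contact is bounded.}
Call a polynomial of degree at most $D$ normalized if its largest coefficient has modulus $1$. The set of pairs $(\xi,P_1)$ with $P_1$ normalized is compact. Since $\psi_\xi$ is analytic and not algebraic, this set is covered by the increasing open sets
$$
\Big\{(\xi,P_1):\ \max_{|\nu|\le j}\big|\partial^\nu[P_1(s,\psi_\xi(s))]_{s=0}\big|>1/j\Big\},\qquad j\ge1.
$$
It is therefore covered by one of them, say the one with $j=J_2$. We shall take $J>J_2$.

Let $P_1$ be a normalized multiple of $P\circ T$, and put $F(s)=P_1(s,\phi(s))$. If $\eta$ is small enough, there is $\nu$ with
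\begin{equation}\label{contact}
|\nu|\le J_2,\qquad|\partial^\nu F(0)|\ge1/(2J_2).
\end{equation}
If $z$ is good with parameter $s$, then $P_1(T^{-1}z)=0$, and so $F(s)=O(N^{B-A})$.

\smallskip

{\it Step 3: covering the parameters.}
Put $A'=4BJ_2+1$. We now fix $A$ and $J$, requiring in addition that $A\ge A'+B+1$ and $\eps J\ge A'+1$. Let $\Pi$ be the Taylor polynomial of $F$ at $0$ of degree $J-1$. Its coefficients are bounded, and $|F-\Pi|\ll N^{-A'-1}$ on $K$. Hence $|\Pi|<N^{-A'}$ at every parameter. By \eqref{contact}, $|\partial^\nu\Pi|\gg1$ on $2K$.

Assertion (i) is trivial if $\rho>N^{-\eps}$. Otherwise, consider a closed cube of the grid $\rho\Z^r$ that contains a parameter. It lies in $2K$. Suppose that $|\Pi|\le N^{-A'}$ on the whole cube. Rescaling the cube, and using the equivalence of norms on polynomials of degree less than $J$, we get
$$
|\partial^\nu\Pi|\ll\rho^{-J_2}N^{-A'}\le N^{-1}
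$$
there, a contradiction. So the cube meets the zero set $V$ of the nonzero polynomial $\Pi^2-N^{-2A'}$, whose degree is less than $2J$.

If $r=1$, then $V$ has $O(1)$ points and (i) follows. Let $r=2$. There are $O(1/\rho)$ grid lines meeting $2K$. At most $2J$ of them lie in $V$, and each of the others meets $V$ in at most $2J$ points. So $O(1/\rho)$ squares in $2K$ have a boundary that meets $V$. Any other square that meets $V$ contains a connected component of $V$, and the number of components is bounded in terms of the degree \cite{Milnor}. This proves (i).

For (ii), take $\rho=N^{-4B}$. Two good points with parameters in the same interval are at distance $O(N^{-3B}+N^{-A})$. Distinct good points are at distance at least $N^{-2B}$, and $A\ge2B+2$. So each interval accounts for at most one good point.
\end{proof}

\section{Linear equations in a regular sequence}\label{SectEq}

From now on $(n_k)$ is regular, with $h$ and $W$ as in Definition \ref{regular}.

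\subsection{Local form of a regular sequence}

Put
$$
H_x(s)=h(x+sW(x))/h(x).
$$

\begin{lem}\label{local}
{\rm(1)} We have $W(x)=o(x)$, and $h$ grows faster than all polynomials. As $x\to\infty$, $H_x(s)\to e^s$ together with all derivatives, uniformly on compact sets.\\
\indent{\rm(2)} If $k<l\le N$, then $n_l/n_k-1\gg1/N$. In particular, for every $X>0$, only $O(1)$ indices $k\le N$ satisfy $n_k=X(1+O(1/N))$.\\
\indent{\rm(3)} We have $L_N\ll1+\max_{x_0\le x\le N}W(x)=o(N)$.\\
\indent{\rm(4)} A smooth positive function from a Hardy field that grows faster than all polynomials is regular.
\end{lem}

\begin{proof}
We have $W'=1-W^2h''/h\to0$. So $W(x)=o(x)$, and the growth of $h$ follows from $(\log h)'=1/W$. Moreover $W(x+sW(x))/W(x)\to1$ locally uniformly in $s$, whence
$$
\log H_x(s)=\int_0^s\frac{W(x)}{W(x+tW(x))}\,dt\to s.
$$
Definition \ref{regular} now gives $H_x^{(j)}(s)/H_x(s)\to1$, which proves (1). For large $k$ we have $h(k+1)/h(k)\ge(1+1/k)^2$, and this gives (2). Assertion (3) follows from $(\log h)'=1/W$.

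In the situation of (4), the functions $xh'/h$ and $W'$ belong to the Hardy field, so they have finite or infinite limits. The first limit is $+\infty$ by the growth assumption. Thus $W=o(x)$ and $W'\to0$, that is, $h''/h'\sim h'/h$. The function $h'=h/W$ satisfies the same assumptions as $h$. By induction, $h^{(j+1)}/h^{(j)}\sim1/W$ for every $j$.
\end{proof}

Fix $0<\eps<1/2$ and let $N$ be large. We partition the integers $k\in(N^\eps,N]$ into {\em cells} according to the value of $\lfloor2N^\eps\log h(k)\rfloor$. For fixed $B$, and uniformly in $X>0$,
\begin{equation}\label{cells}
\{k:X\le n_k\le N^BX\}\ \text{ meets }O(N^\eps\log N)\text{ cells}.
\end{equation}
By Lemma \ref{local}(1), two elements $k,k_0$ of a cell satisfy $|k-k_0|\le N^{-\eps}W(k_0)$. In particular $1\le W(k_0)\le N$, unless the cell is a single point.

A quantity is {\em negligible}, written $O(N^{-\infty})$, if it is $O(N^{-A})$ for every $A$. We write $G\approx G_0$ if each derivative of $G-G_0$, including $G-G_0$ itself, tends to $0$ as $N\to\infty$, uniformly on a fixed neighbourhood of the origin and uniformly in all parameters.

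An {\em arc} is a family $(y_k)$ of one of the following two kinds, where $I$ is a cell, $u>0$ is real and $p\ne0$ is an integer:
$$
y_k=un_k\quad(k\in I),\qquad\qquad y_k=|n_{k+p}-n_k|\quad(k,k+p\in I).
$$
For each index $k_0$ of an arc there is a function $G$ such that
\begin{equation}\label{arc}
\frac{y_k}{y_{k_0}}=G\Big(\frac{k-k_0}{W(k_0)}\Big)+O(N^{-\infty}),\qquad G(0)=1,\qquad G\approx\exp.
\end{equation}
For the first kind, take $G=H_{k_0}$. For the second, put $H=H_{k_0}$ and $z=p/W(k_0)\in[-1,1]$, and take
$$
G(s)=\frac{H(s+z)-H(s)}{H(z)-H(0)}=\frac{\int_0^1H'(s+\theta z)\,d\theta}{\int_0^1H'(\theta z)\,d\theta}.
$$
The error remains negligible because $|n_{k+p}-n_k|\gg n_k/N$. By \eqref{arc}, we have $1/N\ll|y_k/y_{k_0}-1|\le1/2$ for $k\ne k_0$.

\subsection{Equations in two unknowns}

We shall use the functions
$$
\psi_\kappa(s)=\frac{\log(1-\kappa(e^s-1))}{\kappa}\quad(-\tfrac12\le\kappa\le1),\qquad
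\widetilde\psi_\kappa(s)=\frac{\log(1+\kappa e^{-s})}{\kappa}\quad(0\le\kappa\le1),
$$
defined by continuity at $\kappa=0$. Their derivatives, $-e^s/(1+\kappa-\kappa e^s)$ and $-1/(e^s+\kappa)$, are nonconstant M\"obius transforms of $e^s$. So none of these functions is algebraic, and we have two model families.

\begin{prop}\label{two}
There is $A_1=A_1(\eps)\ge2$ such that each of the following problems has $O(1)$ solutions, uniformly in the arcs, the cells and the number $X>0$.\\
\indent{\rm(i)} Given arcs $(y_a)$ and $(y'_b)$, find $(a,b)$ with
$$
|y_a+y'_b-X|\le N^{-A_1}\min(y_a,y'_b).
$$
\indent{\rm(ii)} Given cells $I$ and $I'$, find $(a,b)\in I\times I'$ with $n_b-n_a=X$.\\
\indent{\rm(iii)} Given a cell $I$ and a fixed integer $B\ge1$, find $a\in I$ such that $n_a/X=u/v$ for some integers $1\le u,v\le N^B$.
\end{prop}

\begin{proof}
We may assume each time that there are at least two solutions.

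(i) Fix a solution $(a_0,b_0)$. By symmetry we may assume $\kappa:=y_{a_0}/y'_{b_0}\le1$. Any other solution satisfies
\begin{equation}\label{subtract}
(y_a-y_{a_0})+(y'_b-y'_{b_0})=O(N^{-A_1}y_{a_0}).
\end{equation}
If $b=b_0$, this would force $a=a_0$. So $b\ne b_0$, and then $|y_a-y_{a_0}|\gg y'_{b_0}/N$. Consequently $a\ne a_0$ and $\kappa\gg1/N$, and both $W(a_0)$ and $W(b_0)$ lie in $[1,N]$.

Put $s=(a-a_0)/W(a_0)$ and $t=(b-b_0)/W(b_0)$, and let $G_1,G_2$ be the functions given by \eqref{arc} for the two arcs. Then \eqref{subtract} gives
$$
G_2(t)=1-\kappa(G_1(s)-1)+O(N^{-A_1}).
$$
Hence $t=\kappa\phi(s)+O(N^{-A_1})$, where
\begin{align*}
\phi(s)&=\kappa^{-1}G_2^{-1}\big(1-\kappa(G_1(s)-1)\big)\\
&=(1-G_1(s))\int_0^1(G_2^{-1})'\big(1-\theta\kappa(G_1(s)-1)\big)\,d\theta.
\end{align*}
The integral formula shows that $\phi\approx\psi_\kappa$, however small $\kappa$ may be. The integer point $(a,b)$ lies within $O(N^{1-A_1})$ of $T(s,\phi(s))$, where
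$$
T(s,z)=(a_0+W(a_0)s,\ b_0+\kappa W(b_0)z).
$$
We apply Theorem \ref{points}(ii) with $B=3$, and take $A_1=A+2$.

\smallskip

(ii) Fix a solution $(a_0,b_0)$. Any other solution differs from it in both coordinates. If $n_{b_0}\ge2n_{a_0}$, the argument of (i) applies with $\kappa=-n_{a_0}/n_{b_0}\in[-1/2,0)$. Indeed, the equation $n_b-n_{b_0}=n_a-n_{a_0}$ gives $|\kappa|\gg1/N$ and the same relation between $s$ and $t$.

Otherwise put $\kappa=X/n_{a_0}$, so that $1/N\ll\kappa<1$. Let $w=W(a_0)$, $H=H_{a_0}$, $s=(a-a_0)/w$ and $t=(b-a_0)/w$. Then $H(t)=H(s)+\kappa+O(N^{-\infty})$. By Lemma \ref{local}(1), $t$ is bounded and $t=s+\kappa\phi(s)+O(N^{-\infty})$, where
$$
\phi(s)=\frac{H^{-1}(H(s)+\kappa)-s}{\kappa}=\int_0^1(H^{-1})'(H(s)+\theta\kappa)\,d\theta.
$$
Thus $\phi\approx\widetilde\psi_\kappa$. Apply Theorem \ref{points}(ii) with $T(s,z)=(a_0+ws,\ a_0+ws+\kappa wz)$.

\smallskip

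(iii) Fix a solution $a_0$ and put $\kappa=n_{a_0}/X\in[N^{-B},N^B]$. With $s$ as before, the rational point $(a,u/v)$ is at negligible distance from $T(s,H_{a_0}(s))$, where $T(s,z)=(a_0+W(a_0)s,\kappa z)$. Apply Theorem \ref{points}(ii) with the single model $e^s$.
\end{proof}

\begin{cor}\label{global}
For every $\eps>0$ and every integer $B\ge1$, uniformly in $X>0$, the following hold.\\
\indent{\rm(i)} The equation $un_a+vn_b=X$ has $O(N^\eps)$ solutions $a,b\le N$, uniformly in $u,v>0$.\\
\indent{\rm(ii)} There are $O(N^\eps)$ indices $a\le N$ such that $n_a/X$ is a ratio of two positive integers not exceeding $N^B$.
\end{cor}

\begin{proof}
In (i), each unknown determines the other, so at most $2N^\eps$ solutions have $\min(a,b)\le N^\eps$. If one of the two terms is at most $X/N$, Lemma \ref{local}(2) leaves $O(1)$ choices for the other. By \eqref{cells}, the remaining solutions lie in $O(N^{2\eps}\log^2N)$ pairs of cells, and Proposition \ref{two}(i) applies to each pair. Since $\eps$ is arbitrary, (i) follows. In the same way, (ii) follows from \eqref{cells} and Proposition \ref{two}(iii).
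\end{proof}

\subsection{Proofs of Theorem A and Theorem B}

Corollary \ref{global} gives only $Q_N\ll N^{2+\eps}$. To save a power of $N$, we show that the solutions with a given $d$ fall into few small clusters. Two solutions in the same cluster then yield an equation from which $d$ has disappeared.

\begin{proof}[Proof of Theorem B]
By symmetry, it suffices to count the solutions of
$$
n_a+n_b=n_c+n_d,\qquad c<b\le a<d\le N.
$$
They satisfy $n_d>n_a\ge n_b>n_d-n_a\gg n_d/N$.

By Corollary \ref{global}(i), $O(N^{1+2\eps})$ solutions have $c\le N^\eps$. Suppose next that $c>N^\eps$ and $n_c\le N^{-A_1}n_b$. For each $d$, Proposition \ref{two}(i) with $X=n_d$ and \eqref{cells} leave $O(N^{3\eps})$ pairs $(a,b)$, and these determine $c$. We discard both groups of solutions. In those that remain, all indices lie in cells and
\begin{equation}\label{range}
n_a,n_b,n_c\in[N^{-A_1-2}n_d,\ n_d].
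\end{equation}

Fix $d$ and the cells containing $a$, $b$ and $c$. By \eqref{cells} there are $O(N^{1+4\eps})$ choices in all. Let $\mathcal S$ be the corresponding set of triples $(a,b,c)$. By Proposition \ref{two}, there is a constant $C_0$ such that at most $C_0$ points of $\mathcal S$ have a given value of any one coordinate. Here we use (i) when $c$ is given, and (ii) when $a$ or $b$ is given.

\smallskip

We claim that $\mathcal S$ can be split into $O(N^{3/4})$ clusters of diameter $O(N^{1/4})$. This is clear if $|\mathcal S|\le C_0$. Otherwise none of the three cells is a single point. Fix $(a_0,b_0,c_0)\in\mathcal S$ and put
$$
\kappa=\frac{n_{b_0}}{n_{a_0}},\qquad\vartheta=\frac{n_{c_0}}{n_{b_0}},\qquad s=\frac{b-b_0}{W(b_0)},\qquad t=\frac{c-c_0}{W(c_0)}.
$$
We have $1/N\ll\kappa\le1$ and $0<\vartheta<1$. Subtracting the equations for $(a,b,c)$ and $(a_0,b_0,c_0)$ gives $(a-a_0)/W(a_0)=\kappa\phi(s,t)+O(N^{-\infty})$, where
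$$
\phi(s,t)=\kappa^{-1}H_{a_0}^{-1}\Big(1-\kappa\big[H_{b_0}(s)-1-\vartheta(H_{c_0}(t)-1)\big]\Big).
$$
The integral formula in the proof of Proposition \ref{two}(i) shows that $\phi\approx\psi_{\kappa,\vartheta}$, where
$$
\psi_{\kappa,\vartheta}(s,t)=\kappa^{-1}\log\big(1-\kappa[e^s-1-\vartheta(e^t-1)]\big).
$$
For $(\kappa,\vartheta)\in[0,1]^2$ these functions form a model family. Indeed, given a relation $P(s,t,\psi_{\kappa,\vartheta})=0$, we could divide $P$ by the largest possible power of $t$ and set $t=0$, and obtain a nontrivial relation for $\psi_\kappa$. Apply Theorem \ref{points}(i) with $r=2$, $B=3$, $\rho=N^{-3/4}$ and
$$
T(s,t,z)=(a_0+\kappa W(a_0)z,\ b_0+W(b_0)s,\ c_0+W(c_0)t).
$$
It covers the pairs $(s,t)$ by $O(N^{3/4})$ squares of side $N^{-3/4}$. Since $\phi$ has bounded gradient and the three values of $W$ are at most $N$, the claim follows.

\smallskip

The clusters with at most $3C_0$ points contribute $O(N^{7/4+4\eps})$ solutions in total. In a larger cluster, every point $(a,b,c)$ has a companion $(a+p_1,b+p_2,c+p_3)$ with $0<|p_j|\ll N^{1/4}$ for $j=1,2,3$. Then
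\begin{equation}\label{differences}
(n_{a+p_1}-n_a)+(n_{b+p_2}-n_b)+(n_c-n_{c+p_3})=0.
\end{equation}
We count these points for all $d$ and all cells at once. There are $O(N^{3/4})$ choices of $(p_1,p_2,p_3)$. They determine the signs of the three terms in \eqref{differences}, and two of these signs agree. Choose the index in the remaining term, in at most $N$ ways. By \eqref{range} and \eqref{cells}, the other two indices lie in one of $O(N^{3\eps})$ pairs of cells. For each pair, \eqref{differences} prescribes the sum of the terms of two arcs of the second kind, so it has $O(1)$ solutions by Proposition \ref{two}(i). Finally, $(a,b,c)$ determines $d$. So the larger clusters contribute $O(N^{7/4+3\eps})$ solutions. As $\eps$ is arbitrary, the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem A]
Combine Theorem B, Lemma \ref{local}(3) and Proposition \ref{criterion}.
\end{proof}

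\section{Convergence of dilated series}\label{SectDS}

In the rest of the paper we assume \eqref{H1}. Let $\mathcal C_\gamma$ be the class of real functions $f$ with
$$
\widehat f(0)=0,\qquad\sum_{|u|\ge M}|\widehat f(u)|^2\le M^{-2\gamma}\quad(M\ge1).
$$
Every function satisfying \eqref{H2} is a multiple of a function in $\mathcal C_\gamma$. The estimates below are uniform in $f\in\mathcal C_\gamma$ and in $(c_k)\subset[-1,1]$. Note that $\|f\|_2\le1$.

\subsection{Estimates for the second and fourth moments}

\begin{lem}\label{bessel}
For $f\in\mathcal C_\gamma$, $\eps>0$ and $E\subset\{1,\dots,N\}$,
$$
\Big\|\sum_{k\in E}c_kf(n_kx)\Big\|_2^2\ll\big(N^\eps\|f\|_2^2+N^{-1}\big)|E|.
$$
\end{lem}

\begin{proof}
If $n_k/n_l=u/v$ in lowest terms, then
$$
\int_0^1f(n_kx)f(n_lx)\,dx=\sum_{j\ne0}\widehat f(jv)\overline{\widehat f(ju)}.
$$
This has modulus at most $\|f\|_2^2$, and also at most $\max(u,v)^{-\gamma}$. Take $B\ge2/\gamma$ in Corollary \ref{global}(ii). For each $l$, the modulus is then at most $N^{-2}$ for all but $O(N^\eps)$ values of $k$.
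\end{proof}

Consider the equation
\begin{equation}\label{four}
u_1n_{k_1}+u_2n_{k_2}+u_3n_{k_3}+u_4n_{k_4}=0.
\end{equation}
A solution is {\em trivial} if $\{1,2,3,4\}$ splits into two pairs $\{i,j\}$, each with $k_i=k_j$ and $u_i=-u_j$.

\begin{lem}\label{coeff}
{\rm(i)} Uniformly in $\rho\in[1/N,N]$, there are $O(N^{1-\alpha}\log N)$ pairs of distinct indices $k,l\le N$ with $|n_k/(\rho n_l)-1|\le N^{-9}$.\\
\indent{\rm(ii)} Uniformly in the integers $0<|u_j|\le N$, the equation \eqref{four} has $O(N^{2-\alpha+\eps})$ nontrivial solutions with all $k_j\le N$.
\end{lem}

\begin{proof}
Let $N$ be large. Call $k,l\le N$ {\em neighbours} if $N^{-21}\le n_k/n_l\le N^{21}$. By Lemma \ref{local}(3) and \eqref{H1}, neighbours satisfy $|k-l|\ll N^{1-\alpha}\log N$.

(i) Each of $k,l$ leaves $O(1)$ choices for the other, so we may assume $k,l\ge N^{1-\alpha}$. With $g=\log h$ and $p=k-l\ne0$, we then have
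$$
g(l+p)-g(l)=\log\rho+O(N^{-9}).
$$
On $[N^{1-\alpha},N]$ we have $-g''=W'/W^2\gg N^{-3}$. So the left side is monotone in $l$, with a derivative of modulus $\gg N^{-3}$. Each of the $O(N^{1-\alpha}\log N)$ values of $p$ thus allows at most one $l$.

(ii) Put $t_j=|u_j|n_{k_j}$. We may assume $t_1\ge t_2\ge t_3\ge t_4$. Then $t_2\ge t_1/3$, so $k_1$ and $k_2$ are neighbours. There are three cases.

Suppose that $t_3\le N^{-10}t_1$. Then $u_1u_2<0$ and $|t_2/t_1-1|\le2N^{-10}$. If $k_1\ne k_2$, we choose $(k_1,k_2)$ by (i) and then choose $k_3$, which determines $k_4$. If $k_1=k_2$, then $u_1=-u_2$ and $u_3n_{k_3}=-u_4n_{k_4}$. Here $k_3\ne k_4$, since the solution is nontrivial, and (i) applies to $(k_3,k_4)$. Either way we find $O(N^{2-\alpha}\log N)$ solutions.

Suppose that $t_4\le N^{-10}t_3$. There are $O(N^{2-\alpha}\log N)$ pairs of neighbours $(k_1,k_2)$. Each leaves $O(1)$ choices for $k_3$ by Lemma \ref{local}(2), and then $k_4$ is determined.

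In the remaining case, any two of the four indices are neighbours. Two of the $u_j$ have the same sign. Choose the indices of the other two terms in $O(N^{2-\alpha}\log N)$ ways, and apply Corollary \ref{global}(i).
\end{proof}

\subsection{An invariance principle}

We prove a uniform version of Theorem C. Put
$$
S_n=\sum_{k\le n}c_kf(n_kx),\qquad v_n=\|f\|_2^2\sum_{k\le n}c_k^2.
$$

\begin{theo}\label{uniform}
There is $\delta=\delta(\alpha,\gamma)\in(0,1/2)$ such that, for all $f\in\mathcal C_\gamma$ and $(c_k)\subset[-1,1]$, some Brownian motion $\BM$ on $[0,1]^2$ satisfies
$$
\P\Big(\max_{n\le N}|S_n-\BM(v_n)|>N^{1/2-\delta}\Big)\ll N^{-\delta}\qquad(N\ge1).
$$
\end{theo}

\noindent Theorem C follows by the Borel--Cantelli lemma along $N=2^m$ and by Brownian scaling.

\begin{proof}
Put $\tau=\lceil4/\alpha\rceil$, $\beta=\gamma/5$ and $N_i=i^\tau$. Define the blocks
$$
\Delta_i=\{k:N_{i-1}+i^{\tau-2}<k\le N_i\},
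$$
so that $|\Delta_i|\ll N_i/i$. For $2^m\le i<2^{m+1}$ let $M_i=2^{m/5}$, and let $P_i$ be the part of the Fourier series of $f$ with $|u|\le M_i$. Put $Z_k=c_kP_i(n_kx)$ if $k\in\Delta_i$, and $Z_k=0$ if $k$ lies in no block. Let $X_i=\sum_{k\in\Delta_i}Z_k$. We first consider $N=N_I$, with $I$ large.

\smallskip

{\it Step 1: truncation.}
Fix $m$, and consider the indices $k\in(N_{i-1},N_i]$ with $2^m\le i<2^{m+1}$. There are $O(2^{m\tau})$ of them, of which $O(2^{m(\tau-1)})$ lie in no block. For the others, $f-P_i$ is one fixed function in $\mathcal C_\gamma$, of norm at most $2^{-m\beta}$. Apply Lemmas \ref{bessel} and \ref{RM} to each of the two groups, with $\eps$ small. The maximal partial sum of $c_kf(n_kx)-Z_k$ over this range then has $L^2$-norm $O(2^{m(\tau-\beta)/2})$. Summing over $m$, we get
\begin{equation}\label{step1}
\Big\|\max_{n\le N}\Big|S_n-\sum_{k\le n}Z_k\Big|\Big\|_2\ll N^{1/2}I^{-\beta/2}.
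\end{equation}

{\it Step 2: moments of the blocks.}
We have $M_i^4\le i^{4/5}$ and $N_i^\alpha\ge i^4$. By Lemma \ref{coeff}(ii), the equations \eqref{four} with $0<|u_j|\le M_i$ have in all $O(N_i^2i^{-3})$ nontrivial solutions with $k_j\le N_i$. When a fourth power is expanded and integrated, each of these has a weight of modulus at most $1$. For $E\subset\Delta_i$, the trivial solutions contribute at most $3|E|^2$ to $\|\sum_{k\in E}Z_k\|_4^4$. So every family of disjoint sets $E\subset\Delta_i$ satisfies
\begin{equation}\label{fourth}
\sum_E\Big\|\sum_{k\in E}Z_k\Big\|_4^4\ll N_i^2i^{-2}.
\end{equation}
Let $X_i^*$ be the largest modulus of a partial sum of the $Z_k$ within $\Delta_i$. Applying Lemma \ref{RM} and summing fourth powers over $i$, we obtain
\begin{equation}\label{step2}
\Big\|\max_{i\le I}X_i^*\Big\|_4\ll N^{1/2}I^{-1/5}.
\end{equation}

The variance of $\sum_{j\le i}X_j^2$ is a weighted sum over the solutions of \eqref{four} in which $k_1,k_2$ share a block, $k_3,k_4$ share a block, and $u_1n_{k_1}+u_2n_{k_2}\ne0$. It is therefore at most
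$$
2\sum_{j\le i}|\Delta_j|^2+O(N_i^2i^{-3})\ll N_i^2/i.
$$
By Lemma \ref{coeff}(i), the mean of $\sum_{j\le i}X_j^2$ is
$$
\sum_{j\le i}\|P_j\|_2^2\sum_{k\in\Delta_j}c_k^2+O(M_i^2N_i^{1-\alpha}\log2N_i)=v_{N_i}+O(N_ii^{-2\beta}).
$$
Hence
\begin{equation}\label{variance}
\Big\|\sum_{j\le i}X_j^2-v_{N_i}\Big\|_2\ll N_ii^{-2\beta}.
\end{equation}

{\it Step 3: the martingale.}
Let $w_0=0$, and let $w_i$ be the least integer with $2^{w_i}\ge2^iM_in_{N_i}$. For large $i$ and $k\in\Delta_i$, \eqref{H1} gives
$$
\log(n_k/n_{N_{i-1}})\gg i^{\tau-2}N_i^{\alpha-1}\ge i^2.
$$
So, for large $i$, Lemma \ref{approx} applies to $X_i$ with $w=w_{i-1}$, $w'=w_i$ and $R=i$. The martingale differences $Y_i=\E^{w_i}X_i-\E^{w_{i-1}}X_i$ thus satisfy $\|X_i-Y_i\|_\infty\ll2^{-i}N_iM_i$. Since $\|X_i\|_\infty\le2N_iM_i$, we get
\begin{equation}\label{step3}
\sum_{i\ge1}\big(\|X_i-Y_i\|_\infty+\|X_i^2-Y_i^2\|_\infty\big)\ll1.
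\end{equation}

{\it Step 4: the embedding.}
We use the Skorokhod representation of martingales \cite[Theorem A.1]{HH}, realized on $[0,1]^2$ by the transfer theorem \cite[Theorem 6.10]{Kallenberg}. It provides a Brownian motion $\BM$ and random times $0=\sigma_0\le\sigma_1\le\cdots$ with three properties: $\BM(\sigma_i)=Y_1+\dots+Y_i$; the sequence $\sigma_i-\sum_{j\le i}Y_j^2$ is a martingale; and $\E(\sigma_i-\sigma_{i-1})^2\ll\E Y_i^4$. By \eqref{fourth}, \eqref{variance} and \eqref{step3},
$$
\|\sigma_i-v_{N_i}\|_2\ll N_ii^{-1/2}+N_ii^{-2\beta}\ll NI^{-2\beta}\qquad(1\le i\le I).
$$
Apply this at $O(I^\beta)$ values of $i$ that divide $[0,I]$ into intervals of length $O(I^{1-\beta})$. Both $\sigma_i$ and $v_{N_i}$ are non-decreasing, and $v_{N_i}$ varies by $O(NI^{-\beta})$ on each interval. Therefore
$$
\Big\|\max_{i\le I}|\sigma_i-v_{N_i}|\Big\|_2\ll NI^{-\beta}.
$$
So, outside an event of probability $O(I^{-\beta})$, we have $|\sigma_i-v_n|\le NI^{-\beta/2}$ whenever $N_i\le n<N_{i+1}$ and $n\le N$. Covering $[0,2N]$ by $O(I^{\beta/2})$ intervals and using Doob's inequality on each, we see that
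$$
\sup\{|\BM(s)-\BM(t)|:\ s,t\le2N,\ |s-t|\le NI^{-\beta/2}\}
$$
has $L^4$-norm $O(N^{1/2}I^{-\beta/8})$. Together with \eqref{step1}, \eqref{step2}, \eqref{step3} and Chebyshev's inequality, this gives
$$
\P\Big(\max_{n\le N}|S_n-\BM(v_n)|>N^{1/2}I^{-\beta/16}\Big)\ll I^{-\beta/8}.
$$
Since $N_{I+1}/N_I\to1$, the theorem follows for all $N$, with $\delta=\beta/(20\tau)$.
\end{proof}

\subsection{Proof of Theorem D}

Suppose first that $a_k=O(k^{-(1-\delta)/2})$. Write $a_k=b_kc_k$ with $b_k=Ck^{-(1-\delta)/2}$ and $|c_k|\le1$. Apply Theorem C and put $\xi_k=\BM(v_k)-\BM(v_{k-1})$. The partial sums of $c_kf(n_kx)-\xi_k$ are almost surely $O(N^{1/2-\delta})$. By Abel summation,
$$
\sum_k\big(a_kf(n_kx)-b_k\xi_k\big)
$$
converges almost surely. The $b_k\xi_k$ are independent centered Gaussian variables of variance $\|f\|_2^2a_k^2$. Their series converges almost surely if $\sum a_k^2<\infty$, and diverges almost surely otherwise. By Fubini's theorem, the same alternative holds for \eqref{DS}.

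It remains to treat the case where $|a_k|$ is non-increasing and $|a_N|\sqrt N\to\infty$ along a subsequence. Then $\sum a_k^2=\infty$. Take $c_k=a_k/|a_k|$. If \eqref{DS} converges at $x$, Abel summation gives $S_N(x)=O(1/|a_N|)$, so $S_N(x)/\sqrt N\to0$ along the subsequence. By Theorem C, $S_N/\sqrt N$ converges in law to a nondegenerate Gaussian variable. So the set of such $x$ has measure zero. \hfill$\square$

\section{Discrepancy of dilated sequences}\label{SectDisc}

Let $\chi(y)=\{y\}-1/2$, so that
\begin{equation}\label{saw}
{\bf1}_{[s,t)}(\{y\})-(t-s)=\chi(y-t)-\chi(y-s).
\end{equation}
Let $\chi_j$ be the part of the Fourier series of $\chi$ with $2^j\le|u|<2^{j+1}$. All translates of $\chi_j$ and of $\chi-\sum_{i<j}\chi_i$ belong to $\mathcal C_{1/2}$ and have norm at most $2^{-j/2}$. Let $\delta=\delta(\alpha,1/2)$ and $\ell_N=\sqrt{2N\log\log N}$.

\begin{proof}[Proof of Theorem E]
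Theorem C, applied to ${\bf1}_{[0,1/2)}-1/2$, gives the lower bound. For the upper bound, let $N=2^m$ and
$$
\Psi_j=\max_{n\le N}\sup_t\Big|\sum_{k\le n}\chi_j(n_kx-t)\Big|.
$$
The sum is a trigonometric polynomial in $t$ of degree less than $2^{j+1}$. By Bernstein's inequality, its supremum is at most twice its maximum over $2^{j+5}$ equally spaced points, and at most $O(2^{j/4})$ times its norm in $L^4(dt)$. We treat three ranges of frequencies.

For $2^j\le N^{\delta/2}$, Theorem \ref{uniform} and the Gaussian tail of the Brownian maximum give
$$
\P\big(\Psi_j>4\cdot2^{-j/4}\ell_N+2N^{1/2-\delta}\big)\ll2^j\Big((\log N)^{-4\cdot2^{j/2}}+N^{-\delta}\Big).
$$
The sum over these $j$ is $O(m^{-4})$. So, almost everywhere, none of these events occurs when $m$ is large.

For $N^{\delta/2}<2^j<N$, we integrate fourth powers in both $x$ and $t$. This imposes \eqref{four} together with $u_1+u_2+u_3+u_4=0$, so only $O(2^{3j})$ vectors $(u_1,\dots,u_4)$ occur. By Lemma \ref{coeff}(ii), every family of disjoint intervals $E\subset\{1,\dots,N\}$ satisfies
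$$
\sum_E\iint\Big|\sum_{k\in E}\chi_j(n_kx-t)\Big|^4dx\,dt\ll2^{-4j}\big(2^{2j}N^2+2^{3j}N^{2-\alpha/2}\big).
$$
Lemma \ref{RM} gives $\|\Psi_j\|_4\ll N^{1/2}(2^{-j/4}+N^{-\alpha/8})\log N$. By the Borel--Cantelli lemma, the sum of these $\Psi_j$ is $o(\sqrt N)$ a.e.

For the highest frequencies, let $\mathcal G$ be the set of multiples of $1/\lceil N^{2/3}\rceil$ in $[0,1]$, and put $\chi^*=\chi-\sum_{j<m}\chi_j$. By Lemmas \ref{bessel} and \ref{RM},
$$
\Big\|\max_{t\in\mathcal G}\max_{n\le N}\Big|\sum_{k\le n}\chi^*(n_kx-t)\Big|\Big\|_2\ll N^{1/3+\eps}.
$$
So this maximum is also $o(\sqrt N)$ a.e.

Now fix $J$. Let $\mathcal P_J$ be the set of real trigonometric polynomials with mean zero, degree less than $2^J$ and $L^2$-norm at most $1/2$. It contains the part of \eqref{saw} with $|u|<2^J$. For $N/2<n\le N$, restricting the endpoints $s,t$ to $\mathcal G$ changes $nD_n$ by $O(N^{1/3})$. The three estimates above therefore give, a.e.,
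$$
\limsup_n\frac{nD_n}{\ell_n}\le\limsup_n\ \sup_{P\in\mathcal P_J}\frac1{\ell_n}\Big|\sum_{k\le n}P(n_kx)\Big|+O(2^{-J/4}).
$$
The set $\mathcal P_J$ is a ball in a finite-dimensional space. For each $\eta>0$ it has a finite subset on which every linear form attains at least $1-\eta$ times its supremum. By the law of the iterated logarithm from Theorem C, applied to the elements of such subsets, the first term on the right is at most $1/2$ a.e. Letting $J\to\infty$ completes the proof.
\end{proof}

\end{document}
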